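\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FRONT}{\mathit{FRONT}}
\newcommand{\LOG}{\mathit{LOG}}
\newcommand{\DIR}{\mathit{DIR}}
\newcommand{\SENT}{\mathit{SENT}}

\title{Dynamic Integer Sets with Optimal Rank and Select:\\
Square-Root Upper and Lower Bounds for Updates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast a set of $n$ $w$-bit integers can be updated if rank, select, predecessor, and successor queries must take $O(\log n/\log w)$ time, which is optimal for rank and select. P\v{a}tra\c{s}cu and Thorup [FOCS'14] spend $O(\log n/\log w)$ time on updates too, and left open whether constant time could suffice. We prove the following.
\begin{itemize}
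\item On the word RAM, deterministically and in linear space, the optimal worst-case query time is possible with amortized update time $O(\min\{\sqrt{\log n},\ \log n/\log w\})$.
\item In the cell-probe model, any query time $w^{O(1)}$ for rank or select forces amortized update time $\Omega(\log n/(\sqrt w\log w))$, even with Las Vegas randomization.
\end{itemize}
For $w=\Theta(\log n)$, this determines the update time to be $\sqrt{\log n}$ up to a factor $O(\log\log n)$. The best earlier upper bound was $O(\log^{1/2+\eps}n)$, by Chan and P\v{a}tra\c{s}cu [SODA'10], and we know of no earlier superconstant lower bound. For rank in a bit vector, constant update time is possible when $w\ge\log^{2+\eps}n$ and impossible when $w\le\log^{2-\eps}n$.
\end{abstract}

\section{Introduction}
Let $S$ be a set of $n$ integer keys of $w$ bits each, where $w\ge\log n$ is the word length of a word RAM with the standard instructions, including multiplication. The set is changed by insert$(x)$ and delete$(x)$, and it must answer these queries:
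\begin{itemize}
\item rank$(x)$, the number of keys in $S$ smaller than $x$.
\item select$(r)$, the key of $S$ with rank $r$, if there is one.
\item predecessor$(x)$ and successor$(x)$, each obtained from one rank and one select.
\end{itemize}
P\v{a}tra\c{s}cu and Thorup \cite{PT14} gave a deterministic linear space structure with worst-case time $O(\log n/\log w)$ for every operation. By Fredman and Saks \cite{FS89}, rank and select cannot be faster as long as updates take polylogarithmic time. That lower bound concerns only the queries, and \cite{PT14} points out that it leaves room for the same query time with constant time updates.

We show that updates can be made almost quadratically faster, and that for the standard word length they cannot be made much faster than that. Throughout, $\eps>0$ is an arbitrary constant.

\begin{theorem}\label{thm:upper}
On the word RAM, all the above queries can be answered in worst-case time $O(\log n/\log w)$ and space $O(n)$, with the following amortized update times.
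\begin{enumerate}
\item[(a)] Deterministically, $O(\min\{\sqrt{\log n},\ \log n/\log w\})$.
\item[(b)] If $w\ge\log^{2+\eps}n$, also $O(\log\log n\cdot\log w/\log\log w)$ deterministically, or $O(\log w)$ in expectation with randomization.
\end{enumerate}
For a subset of $\{0,\dots,n-1\}$ with rank as the only query, the same query time and space are possible with deterministic amortized update time $O(1+\log n\cdot(\log w)^{O(1)}/\sqrt w)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Consider a Las Vegas cell-probe data structure with $w$-bit cells, $w\ge\log n$, that maintains a subset of $\{0,\dots,n-1\}$ under insertions and rank queries. Suppose that any sequence of $i$ insertions and $q$ queries, starting from the empty set, takes at most $it_u+qt_q$ probes in expectation, where $t_u\geq 1$ and $t_q=w^{O(1)}$. Then
\[t_u=\Omega\left(\frac{\log n}{\sqrt w\,\log w}\right).\]
The same holds if the queries ask only for the parity of the rank, or if they are select queries.
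\end{theorem}

For $w=\Theta(\log n)$, the best update time thus lies between $\Omega(\sqrt{\log n}/\log\log n)$ and $O(\sqrt{\log n})$, whether we insist on optimal queries or allow any polylogarithmic query time. In particular, the question from \cite{PT14} has a negative answer. For rank in a bit vector, the two theorems agree up to a factor $(\log w)^{O(1)}$ for every $w$, and constant update time becomes possible at word length $\log^{2\pm o(1)}n$.

The closest earlier upper bound is due to Chan and P\v{a}tra\c{s}cu \cite{CP10}. For partial sums with unit updates and for dynamic ranking, they obtained amortized update time $O(\log^{1/2+\eps}n)$ with query time $O(\log n/\log\log n)$. We build on their idea of running a buffer tree \cite{Arg03} on short items packed in words. What is new in Theorem~\ref{thm:upper} is a buffer organization that removes the factor $\log^\eps n$, and the combination with optimal rank and select for all word lengths. Recent work on the problem has concentrated on succinctness \cite{KLZ25,Dom26} and does not lower the update time.

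The trade-offs of P\v{a}tra\c{s}cu and Demaine \cite{PD06} limit fast updates for partial sums when each update adds a word-sized number. For unit updates, that branch of the trade-off loses a factor $w$ and becomes trivial. Lower bounds against fast updates are also known for connectivity \cite{PT11} and interval union \cite{Yu16}, but they are logarithmic and so cannot hold for our problem. Yingchareonthawornchai and Zuzic \cite{YZ26} recently proved that deterministic linear space dictionaries cannot do all operations in constant time. Their bound does not constrain updates when queries may take $\log n/\log w$ time.

Our results have two limitations. The update bounds are amortized, whereas those of \cite{PT14} are worst-case. Also, for general $w$-bit keys and $w\ge\log^2n$, an update still pays for a predecessor search, and we do not know if this is necessary.

\paragraph{Contents and techniques}
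Both bounds come from the same balance. A key has to be accounted for at about $\log n$ time scales. Over a stretch of $\sqrt w$ scales, we can carry $\sqrt w$ of its bits along in packed form, at cost $1/\sqrt w$ per scale, or we can fetch these bits when needed by one random access. Either way, the stretch costs constant time.

Section~\ref{sec:prelim} collects the tools we borrow. In Section~\ref{sec:node} we build a counting node for items of $\sqrt w$ bits. Its buffers are too long for a query to scan, so we arrange that only a constant number of pieces matter to any one query. Section~\ref{sec:tree} uses these nodes in a search tree of very high degree, proving Theorem~\ref{thm:upper}. Section~\ref{sec:lower} contains our main technical contribution, the proof of Theorem~\ref{thm:lower}. There we construct insertions where each key is needed at an unpredictable time scale and an unpredictable bit position. We analyze them through a two-message guessing game.

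\section{Notation and review of previous techniques}\label{sec:prelim}
We write $\lg$ for $\log_2$ and $[m]$ for $\{0,\dots,m-1\}$. We assume that $n$ and $w$ exceed suitable constants. For the upper bounds we also assume $n\ge w^C$ for a large constant $C$, since otherwise \cite{PT14} already gives constant time.

\paragraph{Search structures}
We use three linear space structures as black boxes.
\begin{itemize}
\item The structure of \cite{PT14} supports all our operations deterministically in $O(\log n/\log w)$ time, hence in constant time on $w^{O(1)}$ keys.
\item Exponential search trees \cite{AT07} support updates and predecessor search deterministically in worst-case time $O(\min\{\sqrt{\log n/\log\log n},\ \log\log n\cdot\log w/\log\log w\})$.
\item Y-fast tries \cite{Wil83} with dynamic perfect hashing \cite{DKM94} support predecessor search in worst-case time $O(\log w)$ and updates in expected amortized time $O(\log w)$.
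\end{itemize}

\paragraph{Packed lists}
We will fix a power of two $\lambda$ and set $B=\lambda^8$, with $B^2\le w$. An \emph{item} has at most $B$ bits. Lists of items are stored in consecutive fields of $B+1$ bits, so we can extract or append up to $B$ items in constant time. Given $O(w)$ bits divided into fields, each with a spare bit, the techniques of Fredman and Willard \cite{FW93} let us do the following in constant time: compare all fields with a given value, find the first field selected by such a comparison, and count or add up the selected fields, provided that the result fits in a field.

\paragraph{Small routines}
A \emph{small routine} is a function with $O(B^2)$ input and output bits that has an explicit Boolean circuit of size $B^2(\log B)^{O(1)}$ and depth $(\log B)^{O(1)}$. We need only two such routines, and we let $\tau$ bound the time to evaluate them. There are two ways to set the parameters.

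First, we can take $\lambda$ maximal, so that $B=\Theta(\sqrt w)$. Make the circuit layered with fan-out two, which costs polylogarithmic factors in size and depth. A layer then consists of copying, a fixed permutation of the bits, and bitwise operations. A Bene\v{s} network realizes the permutation with $O(\log w)$ rounds of shifts and masks. Thus $\tau=(\log w)^{O(1)}$, after $w^{O(1)}$ time for computing the masks.

Second, if $w\le\lg^2n$, we can take the largest $\lambda$ for which the inputs have at most $\frac12\lg n$ bits, and tabulate the routines in $o(n)$ time. Then $B=\Theta(\sqrt{\log n})$ and $\tau=O(1)$.

In both cases $\lg\lambda=\Theta(\log w)$ and $\tau\le\lambda$. Choosing the better one, we get
\begin{equation}\label{eq:U}
U:=1+\frac{\tau\log n}{B}=O\left(\min\left\{\sqrt{\log n},\ 1+\frac{\log n\cdot(\log w)^{O(1)}}{\sqrt w}\right\}\right).
\end{equation}
Our first small routine is a sorting network for $2B$ items. With it, sorted lists are merged $B$ items at a time, as in \cite{AH97}. Merge sort then handles $O(\lambda B)$ items in time $O(\tau\lambda\lg\lambda)$.

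\paragraph{Cell probes}
In the cell-probe model, cells and addresses have $w$ bits, only reads and writes are counted, and all state between operations is in memory. The initial memory is fixed but arbitrary. We will use the information transfer method \cite{PD06}, which assigns each read to a time scale according to when the cell was last written. As in \cite{PT11,Yu16}, we turn a small transfer into a communication protocol in which the relevant probes are guessed.

\paragraph{The two-point inequality}
For a real random variable $F$, let $\|F\|_p=(\E|F|^p)^{1/p}$. Bonami's inequality \cite{Bon70} states that $(\frac12|x+y|^p+\frac12|x-y|^p)^{2/p}\le x^2+(p-1)y^2$ for real $x,y$ and $p\ge2$. Let $\xi$ be a uniform sign independent of $(F,G)$. The triangle inequality for $\|\cdot\|_{p/2}$ then gives
\begin{equation}\label{eq:bonami}
\|F+\xi G\|_p^2\le\|F\|_p^2+(p-1)\|G\|_p^2.
\end{equation}

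\section{Buffered counting nodes}\label{sec:node}
This section proves the following lemma.
\begin{lemma}\label{lem:count}
Let $L\le B$ be a positive multiple of $\lg\lambda$. Using $O(2^L)$ space and initialization time, we can maintain a multiset of up to $2^B$ items of $L$ bits, with insertions in amortized time $O(1+\tau L/B)$. The number of items smaller than a given $x$ can be found in worst-case time $O(L/\lg\lambda)$.
\end{lemma}
Items move in batches down a trie of degree $\lambda$. If each buffer were a single word, a query could scan it, but emptying it would move only $B/\lambda$ items per child. This loss of a factor $\lambda$ is the source of the $\eps$ in \cite{CP10}. We will use buffers of $\lambda$ words.

\subsection{Representation}
View an item as $L/\lg\lambda$ digits in base $\lambda$, and consider the complete trie over these digits. Cut the digit positions into \emph{strips} of $\lambda^4$ consecutive positions; the last strip may be shorter. An internal node $v$ belongs to the strip containing the position that it branches on. The \emph{class} of an item at $v$ consists of its digits in this strip. Among items below $v$, a smaller class implies a smaller item, and equal classes imply the same child.

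Items arrive at $v$ in sorted \emph{batches}. The items of a batch that go to one child form a \emph{share}, and those of one class form a \emph{group}. Each group lies within a share. Between operations, $v$ stores:
\begin{itemize}
\item $\SENT$, giving for each child the number of items passed on to the children to its left.
\item $\FRONT$, a list of at most $B$ items.
\item $\LOG$, a list of at most $\lambda B$ items. It is a concatenation of groups, each of size less than $B$.
\item $\DIR$, with one record for each group in $\LOG$, giving its class, size, and position.
\end{itemize}
We maintain the invariant that \emph{each group in $\LOG$ is more than $\lambda$ times larger than every earlier group of the same class}. Since $B=\lambda^8$, a class has at most 8 groups in $\LOG$.

The $\lambda$ counters in $\SENT$ have $B+1$ bits each, so they fit in a word, and we can add a number to a suffix of them in constant time. Even when $\LOG$ temporarily has $2\lambda B$ items, $\DIR$ has only $O(\lambda B\cdot\lambda^4\lg\lambda)=O(B^2)$ bits. Thus each of the $O(2^L/\lambda)$ internal nodes uses $O(\lambda)$ words. Items that reach a leaf are discarded. Finally, an \emph{input list} holds the fewer than $B$ newest items.

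\subsection{Queries}
An item smaller than $x$ is in the input list, or is held by a node on the path to $x$, or has been passed from such a node to a child left of the path. We count the input list in constant time, and then walk down the path.

At a node $v$, we read one counter of $\SENT$ and count the items in $\FRONT$ smaller than $x$. From $\DIR$ we get the total size of the groups whose class is smaller than that of $x$. We also get the at most 8 groups with the same class as $x$. We extract each of these from $\LOG$ and count its items smaller than $x$. All this takes constant time, so the query time is $O(L/\lg\lambda)$.

\subsection{Insertions}
A new item is appended to the input list. When the list has $B$ items, it is sorted and sent to the root as a batch. A node handles a batch as follows, updating $\SENT$ whenever it sends a share to a child.
\begin{enumerate}
\item Send each share with at least $B$ items directly to its child, as one batch.
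\item For each remaining group, let $g$ be its size. Let $c$ be the largest size of a group of the same class in $\LOG$, with $c=0$ if there is none. If $g>\lambda c$, append the group to $\LOG$ and record it in $\DIR$. Otherwise append it to $\FRONT$.
\item If $\FRONT$ has more than $B$ items or $\LOG$ has more than $\lambda B$ items, \emph{flush}: sort all items of both lists together, send each nonempty share to its child as one batch, and empty $\FRONT$, $\LOG$, and $\DIR$.
\end{enumerate}
This preserves the invariant. Step 2 adds fewer than $\lambda B$ items, so a flush involves $O(\lambda B)$ items. Batches in transit use $w^{O(1)}$ scratch space, shared by all our structures.

\paragraph{Implementing Steps 1 and 2}
For a batch of $m$ items, these steps take $O(\tau(1+m/B))$ time, excluding the work at the children. To see this, repeatedly look at the next $B$ items. If they lie in one share, scan for the end of the share and send it. Otherwise, cut just before the last share represented among them, and apply Step 2 to the complete shares before the cut. When fewer than $B$ items remain, apply Step 2 to all of them. Any two consecutive rounds consume at least $B$ items or finish the batch.

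Step 2 on fewer than $B$ items is our second small routine. Its input consists of the items, $\DIR$, the length of $\LOG$, and the position of the strip. The circuit forms a record (class, index) for each item and sorts these together with the records of $\DIR$. Segmented prefix computations give each item its values $g$ and $c$, and the records are sorted back by index. Further sorts and prefix sums separate the items for $\LOG$ from those for $\FRONT$ and produce the new $\DIR$. Each sort or prefix computation acts on $O(B^2)$ bits, so the circuit has the required size and depth.

\paragraph{Amortization}
A batch with fewer than $B$ items can only come from a flush, and we charge its $O(\tau)$ overhead to that flush. A flush then costs $O(\tau\lambda\lg\lambda)$. Outside flushes, an item pays $O(\tau/B)$ per trie level. A flush caused by $\LOG$ is charged to the more than $\lambda B$ items there, at $O(\tau\lg\lambda/B)$ each. Over all $L/\lg\lambda$ levels, these costs sum to $O(\tau L/B)$ per item.

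A flush caused by $\FRONT$ is charged to the more than $B$ items there, at $O(\tau\lambda\lg\lambda/B)$ each. This is affordable because items rarely enter $\FRONT$.
\begin{lemma}\label{lem:front}
Within one strip, an item enters $\FRONT$ at $O(\lambda\lg\lambda)$ nodes.
\end{lemma}
\begin{proof}
Follow the size $g$ of the item's group as it arrives at successive nodes of the strip. These nodes all use the same classes. A group always leaves a node within a single batch, so $g$ never decreases. If the item enters $\FRONT$, then $g<B$, and $\LOG$ holds another group of the same class with size at least $g/\lambda$. The two groups leave in the same flush and the same batch, so $g$ grows by a factor at least $1+1/\lambda$. This can happen at most $1+\lg B/\lg(1+1/\lambda)$ times.
\end{proof}
There are at most $1+L/\lambda^4$ strips. Since $\tau\le\lambda$, the flushes caused by $\FRONT$ cost each item
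\[O\left(\left(1+\frac{L}{\lambda^4}\right)\frac{\tau\lambda^2\lg^2\lambda}{B}\right)=O\left(1+\frac{\tau L}{B}\right).\]
This completes the proof of Lemma~\ref{lem:count}.

\section{Search trees with update time $O(\sqrt{\log n})$}\label{sec:tree}
The \emph{weight} of a tree node is the number of keys below it. The \emph{offset} of a child is the total weight of its left siblings.

\paragraph{Wide nodes}
Consider a node with at most $2^L$ children. We store its weight, a snapshot of the offsets of its children, and two structures from Lemma~\ref{lem:count}. When a key is inserted below child $j$, we add the item $j$ to the first structure. When a key is deleted, we add $j$ to the second. A current offset is then the snapshot value plus one count minus another, found in $O(L/\lg\lambda)$ time. To \emph{refresh} the node, we take a new snapshot from the weights of the children and reinitialize both structures, in $O(2^L)$ time. This must be done at least once every $2^B$ updates through the node.

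\paragraph{Rank in a bit vector}
Let $L$ be the largest multiple of $\lg\lambda$ that is at most $\min\{B,\lg n\}$. Build a static tree of wide nodes with degree $2^L$ over the $n$ bits, and refresh each node after every $2^L$ updates through it. The height is $\lceil\lg n/L\rceil$ and the space is $O(n)$. A rank is the sum of the offsets on a path, so it takes $O(\log n/\log w)$ time. An update that changes a bit takes amortized time $O(U)$. By \eqref{eq:U}, this proves the last claim of Theorem~\ref{thm:upper}.

\paragraph{The tree for general keys}
We rebuild everything after $n_0/2$ updates, where $n_0$ is the size of the set at the previous rebuilding. The tree is weight-balanced, with degrees that first grow as in exponential search trees \cite{AT07} and are then capped. Let $V_0$ be the least power of two that is at least $w^2$. For $i\ge1$, let $\Delta_i$ be the largest power of two that is at most $\min\{\sqrt{V_{i-1}},2^{B/2}\}$, and let $V_i=\Delta_iV_{i-1}$. Note that $\Delta_i\ge w/2\ge\lambda$. The root has the least height $H$ with $V_H\ge n_0/4$. Then
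\begin{equation}\label{eq:height}
\sum_{i=1}^H\lg\Delta_i=O(\log n)\qquad\text{and}\qquad H=O(\log\log n+\log n/B).
\end{equation}
Every other node of height $i$ has weight between $V_i/8$ and $V_i$. A node of height $i\ge1$, including the root, therefore has between $2$ and $48\Delta_i$ children. Each node knows its parent and its index there.

The nodes of height 0 are \emph{buckets}. A bucket is responsible for an interval of the universe and stores its keys in the constant time structure of \cite{PT14}. The left endpoints of the intervals are kept in one of the predecessor structures from Section~\ref{sec:prelim}, with operation time $P$.

A node of height $i\ge1$ is a wide node, where $L_i$ is the least multiple of $\lg\lambda$ with $2^{L_i}\ge64\Delta_i$. Thus $L_i=O(\log\Delta_i)$, $L_i\le B$, and $2^{L_i}=O(\Delta_i^2)$. We refresh it whenever its list of children changes, and also after every $\Delta_i^2\le\min\{V_{i-1},2^B\}$ updates through it. The node uses $O(V_{i-1})$ words. The root thus uses $O(n)$ words, and every other positive height uses $O(n/\Delta_i)=O(n/w)$ words. The total space is $O(n)$.

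\paragraph{Rank}
Find the bucket of $x$, compute the rank of $x$ there, and add the offsets on the path to the root. By \eqref{eq:height}, this takes $O(P+\log n/\log w)$ time.

\paragraph{Select}
We descend from the root, using a guide table in the manner of Dietz \cite{Die89}. At a refresh of a node of height $i$, we record for each multiple $qV_{i-1}$ the last child with offset at most $qV_{i-1}$. We do this up to the weight of the node plus $V_{i-1}$, so the table has $O(\Delta_i)$ entries.

To select rank $r$ below the node, we look up $q=\lfloor r/V_{i-1}\rfloor$. Offsets have moved by at most $V_{i-1}$ since the snapshot. Hence both the recorded child and the child containing rank $r$ have snapshot offsets within $O(V_{i-1})$ of $r$. Consecutive snapshot offsets differ by $\Omega(V_{i-1})$, so these two children are $O(1)$ positions apart. We find the right child by computing $O(1)$ current offsets, subtract its offset from $r$, and continue. The total time is $O(\log n/\log w)$.

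\paragraph{Updates}
Find the bucket and update it. If the set has changed, report the change to all ancestors. By Lemma~\ref{lem:count} and \eqref{eq:height}, the amortized time, including periodic refreshes, is
\begin{equation}\label{eq:update}
O(P+H+\tau\log n/B)=O(P+\log\log n+U).
\end{equation}
We then restore the weight bounds from the bottom up. A node of height $i$ that is too light is merged with an adjacent sibling. A node that is too heavy, or a merged node of weight above $3V_i/4$, is split as evenly as its children allow. The new nodes have weights between $V_i/4-1$ and $3V_i/4$, so each takes $\Omega(V_i)$ updates to violate the bounds again.

Refreshing the new nodes and their parent costs $O(\Delta_i^2+\Delta_{i+1}^2)=O(V_i)$. For buckets, the cost is $O(V_0)$ plus $O(1)$ updates to the predecessor structure. Rebalancing therefore adds $O(H)$ amortized time. Global rebuilding takes linear time and creates weights in the same range, so it is also covered by \eqref{eq:update}.

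\paragraph{Proof of Theorem~\ref{thm:upper}}
For (a), take $P=O(\sqrt{\log n/\log\log n})$. By \eqref{eq:U}, the bound \eqref{eq:update} is $O(\sqrt{\log n})$. For (b), we have $U=O(1)$, and we take $P=O(\log\log n\cdot\log w/\log\log w)$ or $P=O(\log w)$. In each case, we use our tree when the resulting update bound is at most $\log n/\log w$, and the structure of \cite{PT14} otherwise, deciding at each global rebuilding. Whenever our tree is used, $P=O(\log n/\log w)$, so the query time is as claimed.

\section{Lower bounds}\label{sec:lower}
We now prove Theorem~\ref{thm:lower}. The plan is to look at a block of insertions inside a longer window of time. A few keys of the block share a prefix of random length with keys elsewhere in the window, and queries will ask for the bit following that prefix. The block reads too little from its past to learn which bits are wanted. The rest of the window then reads too little from the block to recover them. We first isolate this situation as a game.

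\subsection{A guessing game}
The parameters are integers $m,h,Q$ and a probability $\rho\le1/2$, such that $p=h/\rho$ is an integer and $Q\ge8p$. A \emph{stub} is a random bit string with length uniform in $[h]$ and with uniform bits.

Bob has a table $\Theta$ with $m$ rows of $Q$ independent stubs. Independently, each $j\in[m]$ is \emph{marked} with probability $\rho$. If $j$ is marked, a uniformly random position in row $j$ is selected, and $D_j$ is the stub there. Otherwise $D_j=\bot$. Alice has strings $Y_j\in\{0,1\}^h$, $j\in[m]$, which are independent and uniform subject to $Y_j$ starting with $D_j$ when $j$ is marked. For marked $j$, let $X_j$ be the bit of $Y_j$ that follows $D_j$.

Bob sends $b$ bits that depend on $\Theta$. Alice replies with $b$ bits that depend on $Y$ and on Bob's message. Bob is then told the marks and the selected positions. He wins if he guesses $X_j$ for all marked $j$.

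We need an exponentially small bound on the winning probability. This is a direct product statement for a variant of augmented indexing \cite{MNSW98}. General theorems of this kind are known for bounded rounds \cite{JPY12}, but we give a direct proof for our distribution. We start without Bob's message. The use of hypercontractivity here follows the work of Ben-Aroya, Regev, and de Wolf on random access codes \cite{BRW08}.

\begin{lemma}\label{lem:one}
Given $D$ and a $b$-bit function of $Y$, the probability of guessing all the $X_j$ is at most $2^{b/p}(1-\rho/4)^m$.
\end{lemma}
\begin{proof}
We can generate $(Y,D)$ by first picking $Y$ uniformly, and then independently picking the marks and the lengths of the prefixes $D_j$. Fix a guessing rule that depends only on $D$, and let $f(Y)$ be its success probability over the marks and lengths. We prove by induction on $m$ that
\begin{equation}\label{eq:moment}
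\|f\|_p\le(1-\rho/4)^m.
\end{equation}
The case $m=0$ is trivial. For $m\ge1$, put $\gamma=(1-\rho/4)^{m-1}$ and $Y'=(Y_1,\dots,Y_{m-1})$. Let $F(Y')$ be the success probability given that index $0$ is unmarked.

Now suppose that index $0$ is marked with length $z\in[h]$. For $x\in\{0,1\}$, let $\alpha_{z,x}$ be the probability that the guess for $X_0$ is $x$ and all other guesses are right. Set $\alpha_z=\alpha_{z,0}+\alpha_{z,1}$ and $\beta_z=\alpha_{z,0}-\alpha_{z,1}$. These are functions of $Y'$ and the first $z$ bits of $Y_0$. Let $\xi_z=1$ if the next bit of $Y_0$ is $0$, and $\xi_z=-1$ otherwise. Then
\[f=\Big((1-\rho)F+\frac{\rho}{2h}\sum_{z\in[h]}\xi_z\beta_z\Big)+\frac{\rho}{2h}\sum_{z\in[h]}\alpha_z.\]
By induction, $\|F\|_p\le\gamma$. Applying the induction hypothesis for each value of the first $z$ bits of $Y_0$, we also get $\|\beta_z\|_p\le\|\alpha_z\|_p\le\gamma$.

The sign $\xi_z$ is independent of $(F,\beta_0,\dots,\beta_z,\xi_0,\dots,\xi_{z-1})$. By $h$ applications of \eqref{eq:bonami}, the squared norm of the term in parentheses is at most
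\[\gamma^2\Big((1-\rho)^2+p\cdot h\cdot\frac{\rho^2}{4h^2}\Big)=\gamma^2\big((1-\rho)^2+\rho/4\big)\le\gamma^2(1-3\rho/4)^2,\]
using $\rho\le1/2$. The remaining term has norm at most $\gamma\rho/2$. This proves \eqref{eq:moment}.

Each value $\pi$ of the $b$-bit function defines a rule, with success function $f_\pi$. The overall success probability is at most
\[\E\max_\pi f_\pi\le\Big(\sum_\pi\E f_\pi^p\Big)^{1/p}\le2^{b/p}(1-\rho/4)^m.\qedhere\]
\end{proof}

To handle Bob's message, we play many independent rounds against the same table. This is the multi-instance technique for removing advice; see, e.g., \cite{CGLQ20}.

\begin{lemma}\label{lem:two}
Bob wins the game with probability at most $2^{2b/p}(1-\rho/8)^m$.
\end{lemma}
\begin{proof}
Fix a possible message $\sigma$ from Bob. Alice's reply to $\sigma$ is a function of $Y$. Let $\phi_\sigma(D)$ be the best possible probability, conditioned on $D$, of guessing all the $X_j$ from this reply. Given $\Theta$ and the selections, the distribution of $Y$ depends only on $D$. Hence Bob wins with probability at most $\E\max_\sigma F_\sigma(\Theta)$, where $F_\sigma(\Theta)=\E[\phi_\sigma(D)\mid\Theta]$.

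Let $\mu$ be the distribution of a single $D_j$. Suppose that we fix $D_j$ arbitrarily for $j$ in some set $K$, and draw the other $D_j$ independently from $\mu$. Then
\begin{equation}\label{eq:fixed}
\E\,\phi_\sigma(D)\le2^{b/p}(1-\rho/4)^{m-|K|}.
\end{equation}
Indeed, we can condition also on $Y_j$ for $j\in K$ and apply Lemma~\ref{lem:one} to the other indices.

We have $\E F_\sigma^p=\E\prod_{r=1}^p\phi_\sigma(D^r)$, where $D^1,\dots,D^p$ come from independent rounds of marks and selections in the same table. Condition on the first $r-1$ rounds, exposing only the stubs they select. The rows remain independent. In row $j$, round $r$ selects an exposed position with probability at most $\rho p/Q\le\rho/8$. Otherwise it gives $\bot$ or a fresh stub. So the conditional distribution of $D^r_j$ is pointwise at most $\mu+(\rho/8)\nu_j$ for some probability distribution $\nu_j$. Expanding the product over $j$ and using \eqref{eq:fixed}, we bound the conditional expectation of $\phi_\sigma(D^r)$ by
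\[2^{b/p}\sum_{K\subseteq[m]}(\rho/8)^{|K|}(1-\rho/4)^{m-|K|}=2^{b/p}(1-\rho/8)^m.\]
It follows that $\|F_\sigma\|_p\le2^{b/p}(1-\rho/8)^m$. As in Lemma~\ref{lem:one}, maximizing over the $2^b$ messages $\sigma$ costs another factor $2^{b/p}$.
\end{proof}

\subsection{The operation sequence}
Let $t_q\le w^c$ for a constant $c\ge0$. We may assume $t_u\le w$ and $\lg n\ge6\sqrt w$, for otherwise Theorem~\ref{thm:lower} is trivial. Set
\[a=\lceil(c+3)\lg w\rceil,\quad s=\lfloor\sqrt w/a\rfloor,\quad h=sa,\quad k=\lfloor\lg n/(6h)\rfloor,\quad N=2^{3hk}.\]
Then $\sqrt w/2\le h\le\sqrt w$ and $k\ge\lg n/(12\sqrt w)$. The game will be played with this $h$, with $\rho=1/(s+1)$, and with $Q=8w$. Thus $p=h(s+1)$ satisfies $w/(2a)\le p\le w$.

We make one insertion at each time $t\in[N]$. Its key consists of $k$ \emph{segments} of $3h$ bits each, most significant first, followed by the $3hk$ bits of $t$. The keys are thus distinct and belong to $[n]$.

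\paragraph{Levels and rows}
For each \emph{stage} $i\in[k]$ and each $d\in[s]$, we have a \emph{level} $\ell=3hi+da$. Its \emph{blocks} and \emph{windows} are the aligned time intervals of lengths $2^\ell$ and $2^{\ell+a}$, respectively. A window of one level lies within a block of any higher level. The \emph{lane} of a key at level $\ell$ is its first $\ell+4$ bits. For each level, each window of that level, and each possible lane, we draw an independent \emph{row} of $Q$ stubs.

\paragraph{Insertions}
The segments of the key inserted at time $t$ are generated in order. For segment $i$, we start with $3h$ fresh uniform bits and choose a \emph{type}. The type is ``none'' with probability $1/2$, and each $d\in[s]$ with probability $1/(2s)$. For type none, the segment is finished. For type $d$, let $\ell=3hi+da$, and take the row for the level-$\ell$ window containing $t$ and the current level-$\ell$ lane of the key. We select a uniformly random position in this row, and overwrite the bits just after the lane with the stub found there.

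The lane ends within the first $h$ bits of the segment, so the last $h$ bits are never overwritten. Since stubs have uniform bits, each segment is uniform, even conditioned on all choices in earlier stages.

\paragraph{Queries}
At the end of each window, for each lane $u$ and each stub $e$ in its row, we ask for the ranks of $ue0$ and $ue1$, both padded with zeros. The difference is the number of inserted keys that start with $ue0$. When several windows end together, lower levels go first. We regard these queries as part of their window and of all enclosing blocks and windows of higher levels, but not as part of any block of their own level.

Each level has $2^8wN/2^a$ queries, and there are at most $w$ levels. The queries therefore contribute at most $2^8w^{c+2}N/2^a\le N$ to the cost. We fix the coins of the data structure so that it is deterministic and makes at most $(t_u+1)N\le2wN$ probes in expectation over our sequence.

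We will need that keys do not crowd into few lanes.
\begin{lemma}\label{lem:spread}
Fix an insertion $t$ and an aligned interval of length $2^{3hi+e}$ containing it, where $e\geq0$. In expectation, at most $2+2^e$ other insertions in the interval agree with $t$ on the first $i$ segments.
\end{lemma}
\begin{proof}
If another insertion shares no window with $t$ in the stages before $i$, then the first $i$ segments of the two keys are independent and uniform. Such insertions contribute at most $2^e$ to the expectation. Let $c_i$ be the expected number of other insertions that do share such a window with $t$ and agree with it on the first $i$ segments. It suffices to show $c_i\le2$, and clearly $c_0=0$.

The insertions counted by $c_{i+1}$ lie in the aligned interval of length $2^{3hi+h}$ containing $t$. In expectation, at most $c_i+2^h$ other insertions there agree with $t$ on the first $i$ segments. Each of these agrees with $t$ on the last $h$ bits of the next segment with probability $2^{-h}$. Hence $c_{i+1}\le(c_i+2^h)2^{-h}\le2$.
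\end{proof}

\subsection{Information transfer}
A read \emph{crosses} level $\ell$ if it and the latest write to the same cell are in the same window of level $\ell$, but not in the same block of level $\ell$. By the nesting of windows and blocks, a read crosses at most one level.

\begin{lemma}\label{lem:transfer}
For each level $\ell>0$, the expected number of reads crossing $\ell$ is at least $10^{-5}\rho N/a$.
\end{lemma}
\begin{proof}
Suppose not, and write $\ell=3hi+da$. Let $J$ be a uniformly random block of level $\ell$, and let $W$ be its window. Note that $|J|=2^\ell\ge2^a\ge w^3$.

\medskip\noindent\emph{Finding the game.}
Call an insertion in $J$ a \emph{candidate} if its type in stage $i$ is none or $d$. A candidate is \emph{good} if no other insertion in $J$ has the same level-$\ell$ lane. Let $m$ be the number of good insertions.

An insertion is a candidate with probability at least $1/2$. The last $da+4$ bits of a candidate's lane are uniform, and independent of its earlier segments and of the other lanes. By Lemma~\ref{lem:spread}, a candidate fails to be good with probability at most $(2+2^{da})2^{-da-4}\le3/16$. Thus $\E m\ge|J|/3$. Since $m\le|J|$, we get
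\begin{equation}\label{eq:good}
\Pr[m\ge|J|/6]\ge1/5.
\end{equation}

We now expose random choices in two steps. First we expose $J$, the set of candidates, and all other choices except the following:
\begin{itemize}
\item the level-$\ell$ rows of $W$;
\item for each candidate, whether its stage-$i$ type is none or $d$, the position it selects in that stage, and the $h$ fresh bits following its lane.
\end{itemize}
This determines the lanes of all insertions in $J$, hence also which ones are good. Second, we expose the remaining choices of the candidates that are not good, and the rows of all lanes that do not belong to good insertions. We call the exposed information \emph{public}.

Given the public information, what remains is exactly an instance of the game. The table $\Theta$ consists of the rows of the $m$ good insertions. A good insertion is marked if it has type $d$, which happens with probability $\frac{1/(2s)}{1/2+1/(2s)}=\rho$. Its string $Y_j$ consists of the $h$ bits following its lane in the final key.

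Moreover, all operations before $W$ are public. The operations in $J$ are determined by $Y$: its queries and its other insertions are public, and the later segments of a good key are determined by $Y_j$ and public choices. The operations in $W$ outside $J$ are determined by $\Theta$.

\medskip\noindent\emph{Fixing a cheap instance.}
Let $A_1$ be the set of writes in $W$ before $J$ whose values are read in $J$. Let $A_2$ be the set of writes in $J$ whose values are read in $W$ after $J$. These reads cross level $\ell$. Averaging over $J$, both sets have expected size at most $10^{-5}\rho|J|/a$. Also, the expected number of probes in $W$ is at most $2w2^a|J|$. Put
\[T=\lceil3\cdot10^{-4}\rho|J|/a\rceil\qquad\text{and}\qquad M=60w2^a|J|.\]
Call an execution \emph{cheap} if $|A_1|\le T$, $|A_2|\le T$, and $W$ makes at most $M$ probes. By Markov's inequality, each of the three conditions fails with probability at most $1/30$. Using \eqref{eq:good}, we can fix the public information so that $m\ge|J|/6$ and the execution is cheap with conditional probability at least $1/10$.

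We identify a write in $A_1$ by its number among the probes of $W$, and a write in $A_2$ by its number among the probes of $J$. In a cheap execution, both are subsets of $[M]$ of size at most $T$. We have $eM/T=O(w^{3/2}2^a)$, which is at most $2^{2a}$. So there are at most $(eM/T)^{2T}\le2^{4aT}$ possible pairs. Fix a pair $(A_1^*,A_2^*)$ such that, with probability at least $2^{-4aT}/10$, the execution is cheap and $(A_1,A_2)=(A_1^*,A_2^*)$.

\medskip\noindent\emph{The protocol.}
Bob runs all operations up to the start of $J$. He sends the address and value of each write numbered in $A_1^*$. Alice applies these writes to the public memory from the start of $W$, and runs $J$. She sends the address and value of each write numbered in $A_2^*$. Bob applies these writes to his memory from the start of $J$, and runs the rest of $W$. If a number does not denote a write, or a simulation of a part of $W$ exceeds $M$ probes, the player continues arbitrarily. Both messages fit in $b=2wT$ bits.

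Suppose that the execution is cheap and $(A_1,A_2)=(A_1^*,A_2^*)$. By induction over the probes, every simulated read returns its true value, so Bob obtains the correct answers to the queries of $W$. Consider a marked $j$ with lane $u$. Once Bob is told the selected position, he knows $D_j$, and he gets the number of inserted keys starting with $uD_j0$. He knows all keys except the good ones, so he can subtract their contribution. The other good keys have different lanes. The remainder is therefore $1$ if $X_j=0$, and $0$ if $X_j=1$. Thus Bob wins.

Since $2b/p\le8aT$, Lemma~\ref{lem:two} gives
\[2^{-4aT}/10\le2^{8aT}(1-\rho/8)^m\le2^{8aT-\rho|J|/48}.\]
Consequently,
\[\rho|J|/48\le12aT+4\le0.0036\,\rho|J|+12a+4.\]
This is false for large $w$, because $\rho|J|\ge w^{5/2}$ and $a=O(\log w)$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:lower}}
Summing Lemma~\ref{lem:transfer} over the $ks-1$ positive levels, we get
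\[t_u+1\ \ge\ \frac{10^{-5}(ks-1)}{(s+1)a}\ =\ \Omega(k/a)\ =\ \Omega\left(\frac{\log n}{\sqrt w\,\log w}\right).\]
As $t_u\ge1$, this is the claimed bound for rank. Bob only has to distinguish a remainder of $0$ from a remainder of $1$, so parities of ranks suffice. Finally, a rank can be computed by binary search with $O(\log n)$ select queries. This keeps the query time at $w^{O(1)}$, so the bound holds for select as well.

\end{document}
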